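\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{problem}[lem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\nf}{{\mathfrak n}}
\newcommand{\pf}{{\mathfrak p}}
\newcommand{\Pf}{{\mathfrak P}}
\newcommand{\K}{{\bf K}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
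\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title[The cuspidal spectrum determines the number field]
{The cuspidal spectrum of $\SL(2)$ determines the number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and $\Gamma\subset\SL(2,F)$ a congruence subgroup.
Let $X$ be the corresponding non-compact quotient of a product of hyperbolic
planes and hyperbolic $3$-spaces. We prove that the eigenvalues of the Laplace
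operator on the cusp forms of $X$ determine $F$ up to isomorphism, and hence the
commensurability class of $X$. Among quotients by principal congruence
subgroups they determine $X$ up to isometry. No Hecke eigenvalues or scattering
data are assumed to be known, and the results are unconditional. We locate the
singularities of the cuspidal wave trace by means of the trace formula and the
explicit formula for Hecke $L$-functions. They are separated from each other by
o-minimal point counting and a theorem of Ax.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a number field, $\cO_F$ its ring of integers and $S_\infty$ its set
of archimedean places. For $v\in S_\infty$ let $\bH_v$ be the hyperbolic plane
if $v$ is real and hyperbolic $3$-space if $v$ is complex. Let $ds_v^2$ be the
metric of curvature $-1$ on $\bH_v$. The group $\SL(2,F)$ acts on
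$\widetilde X=\prod_{v\in S_\infty}\bH_v$, and the invariant metrics on
$\widetilde X$ are
\begin{equation}\label{metric}
ds^2=\sum_{v\in S_\infty}b_v\,ds_v^2,\qquad b_v>0.
\end{equation}
We call the metric \emph{standard} if all $b_v$ are equal to $1$. For a non-zero
ideal $\nf\subset\cO_F$ let $\Gamma(\nf)$ be the kernel of
$\SL(2,\cO_F)\to\SL(2,\cO_F/\nf)$. Let $\Gamma\subset\SL(2,F)$ be a congruence
subgroup, that is, a subgroup which contains some $\Gamma(\nf)$ with finite
index. Then $X=\Gamma\bs\widetilde X$ is a non-compact orbifold of finite
volume. It is a Hilbert modular variety if $F$ is totally real and a Bianchi
orbifold if $F$ is imaginary quadratic. On the space of cusp forms the Laplace
operator of $X$ has pure point spectrum
\[
0<\lambda_1\le\lambda_2\le\cdots.
\]
This sequence, with multiplicities, will be called the \emph{cuspidal spectrum}
of $X$. In this article we ask how much of the arithmetic of $X$ it remembers.

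For compact locally symmetric spaces the analogous question has a long history.
The isospectral manifolds constructed by Vign\'eras \cite{Vi} and Sunada
\cite{Su} are commensurable. Reid \cite{Re} proved that isospectral compact
arithmetic hyperbolic surfaces are always commensurable, and Chinburg, Hamilton,
Long and Reid \cite{CHLR} proved the same in dimension three. Prasad and
Rapinchuk \cite{PR1} treated the arithmetic quotients attached to absolutely
simple real groups. They obtained commensurability for most types; by
\cite{LSV} some exceptions are necessary. In higher rank their results depend on
Schanuel's conjecture, because the square of the length of a closed geodesic is
a quadratic form in logarithms of algebraic numbers. Bhagwat, Pisolkar and Rajan
\cite{BPR} avoid the conjecture by assuming that the uniform lattices are
representation equivalent, which is more than isospectrality. For recent work on
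the spectral rigidity of closed congruence hyperbolic manifolds see \cite{KM}.

In the results on isospectral manifolds, compactness is needed in order to pass
from eigenvalues to lengths of closed geodesics \cite{DG}, \cite{DKV},
\cite[Theorem 10.1]{PR1}; compare the discussion in \cite[\S1]{PR2}. On a
non-compact quotient the trace formula also contains the continuous spectrum.
For hyperbolic surfaces with cusps one recovers the lengths from the eigenvalues
together with the resonances \cite{Mu}. The eigenvalues alone are not expected
to suffice, since the work of Phillips and Sarnak \cite{PS} indicates that a
generic surface has very few of them. Congruence quotients, on the other hand,
carry many cusp forms \cite{Sel}, \cite{Ef}, and their spectrum and arithmetic
are expected to determine each other to a large extent \cite{Ra}. This leaves
the following problem.

\begin{problem}\label{problem}
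Does the cuspidal spectrum of a non-compact irreducible congruence locally
symmetric space determine its field of definition and its commensurability
class?
\end{problem}

We are not aware of an earlier result on this problem in real rank greater than
one. We solve it for $\SL(2)$ over all number fields, where the real rank
$\#S_\infty$ can be arbitrarily large. Groups of other types are not treated
here. The main result is the following.

\begin{theo}\label{main-thm}
Let $F$ and $F'$ be number fields and let $\Gamma\subset\SL(2,F)$ and
$\Gamma'\subset\SL(2,F')$ be congruence subgroups. Equip the quotients $X$ and
$X'$ with any metrics of the form \eqref{metric}. If $X$ and $X'$ have the same
cuspidal spectrum, then $F\cong F'$. In particular, if both metrics are
standard, then $X$ and $X'$ have a common finite Riemannian covering.
\end{theo}

For principal congruence subgroups the level is determined as well.

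\begin{cor}\label{cor-principal}
Let $X=\Gamma(\nf)\bs\widetilde X$ and $X'=\Gamma(\nf')\bs\widetilde X'$ carry
the standard metrics. If they have the same cuspidal spectrum, then there is an
isomorphism $F\to F'$ which maps $\nf$ to $\nf'$. Hence $X$ and $X'$ are
isometric.
\end{cor}

Thus the Laplace eigenvalues of the Maass cusp forms for $\SL(2,\cO_F)$ form a
complete invariant of $F$. The Dedekind zeta function does not have this
property \cite{Pe}. Note that we are given only the eigenvalues of the total
Laplacian, and not those of the Laplacians of the individual factors. If
$F\ne\Q$ has a real place, then every subgroup of finite index in
$\SL(2,\cO_F)$ is a congruence subgroup \cite{Ser}, and Theorem \ref{main-thm}
applies to all of them.

The corollary is a consequence of an adelic refinement of Theorem
\ref{main-thm}. Let $\A_f$ be the ring of finite adeles of $F$, let
$\hO\subset\A_f$ be the closure of $\cO_F$, and let $K_f$ be the closure of
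$\Gamma$ in $\SL(2,\A_f)$. Put
\[
\cT(\Gamma):=\{\pm\sigma(\tr k)\colon k\in K_f,\ \sigma\in\Aut(F)\}.
\]
This is a compact subset of $\hO$.

\begin{theo}\label{main-thm-adelic}
Let $\Gamma,\Gamma'\subset\SL(2,F)$ be congruence subgroups. If $X$ and $X'$,
with the standard metric, have the same cuspidal spectrum, then
$\cT(\Gamma)=\cT(\Gamma')$.
\end{theo}

We describe the method. The only spectral invariant that we use is the set
$\Sigma(X)$ of all $t>0$ in the singular support of the cuspidal wave trace
\begin{equation}\label{wave-trace}
W(t):=\sum_{j\ge1}\cos\bigl(t\sqrt{\lambda_j}\bigr).
\end{equation}
So in all statements finitely many eigenvalues may be changed, and the cuspidal
spectrum may be replaced by the discrete spectrum. The set $\Sigma(X)$ is not
the set of lengths of closed geodesics. Already for $\SL(2,\Z)$, Selberg's
formula \cite{Sel} shows that the continuous spectrum produces singularities at
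the points $2\log p^k$, $p$ prime. In general we write the intertwining operator
as a quotient of Hecke $L$-functions times local operators and proceed as in
Weil's explicit formula \cite{We}. It turns out that the extra singularities lie
at points of the form
\begin{equation}\label{extra}
\Bigl(\sum_{v\in I}4b_v(\log|\alpha_v|)^2\Bigr)^{1/2},\qquad\alpha\in\cO_F,
\end{equation}
where $I$ omits at most one archimedean place (Theorem \ref{thm-poisson}).

Two difficulties remain. A singularity at \eqref{extra} could cancel the one
that comes from a closed geodesic of $X$. Moreover, a length of $X$ could agree
by accident with a length of $X'$ or with one of the extra points of $X'$. Both
events are quadratic relations between logarithms of algebraic numbers, and for
a given geodesic we cannot exclude them. We show instead that they affect only
$O(e^{\eta L})$ of the relevant traces with length at most $L$, for every
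$\eta>0$ (Proposition \ref{prop-coinc}). This uses Pila's form \cite{Pi} of the
Pila--Wilkie theorem \cite{PW} and the theorem of Ax \cite{Ax}, in the spirit of
the method of Pila and Zannier \cite{PZ}. Since $\Gamma$ supplies exponentially
many such traces, some geodesic is unaffected. The field is then read off from
the Galois module spanned by its eigenvalues. The idea of using elements with
generic Galois action for this purpose is due to Prasad and Rapinchuk
\cite{PR1}.

\section{Preliminaries}

We regard all number fields as subfields of $\Qb\subset\C$. The usual absolute
value on $\C$ is denoted by $|\cdot|$, the idele norm by $|\cdot|_\A$, and the
absolute logarithmic Weil height by $\hgt$. Put $d=[F:\Q]$ and $r=\#S_\infty$.
Let $G=\SL(2)$ and
\[
m(x)=\begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix},\qquad
n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix}.
\]
Let $\K=\prod_v\K_v$, where $\K_v$ is $\SO(2)$, $\SU(2)$ or $G(\cO_v)$ according
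as $v$ is real, complex or finite.

Let $v\in S_\infty$ and put $\rho_v=[F_v:\R]/2$. A bi-$\K_v$-invariant function
$f_v\in C_c^\infty(G(F_v))$ can be written as
$f_v(x)=k_v(\tr(x^*x)-2)$ with $k_v\in C_c^\infty([0,\infty))$. Its Abel
transform is the even function
\begin{equation}\label{abel}
g_v(u)=Q_v(2\cosh u-2),\qquad Q_v(y)=\int_{F_v}k_v(y+|z|^2)\,dz.
\end{equation}
For a suitable Haar measure, $f_v$ acts on the eigenfunctions of the Laplacian
of $\bH_v$ with eigenvalue $\rho_v^2+\nu^2$ by the scalar
$\int g_v(u)e^{i\nu u}du$. The inversion formulas are
\begin{equation}\label{abel-inv}
k_v(y)=-\frac1\pi\int_y^\infty\frac{Q_v'(y')}{\sqrt{y'-y}}\,dy'
\quad(v\text{ real}),\qquad
k_v(y)=-\frac1\pi Q_v'(y)\quad(v\text{ complex}).
\end{equation}
Taking the Abel transform in each variable gives a topological isomorphism
$f_\infty\mapsto g$ from the bi-invariant functions in $C_c^\infty(G(F_\infty))$
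onto the functions in $C_c^\infty(\R^r)$ which are even in each variable
\cite[Ch.~IV]{He}. We put $h(\nu)=\int g(u)e^{i\langle\nu,u\rangle}du$.

\begin{lem}\label{lem-abel}
Let $u_0\ge0$ and $y_0=2\cosh u_0-2$. Let $\omega$ be a Radon measure supported
in $[y_0,\infty)$ which has a smooth density on $(y_0,\infty)$. Then
$g_v\mapsto\int k_v\,d\omega$ is given by an even distribution on $\R$ which
vanishes for $|u|<u_0$ and is smooth for $|u|>u_0$.
\end{lem}
\begin{proof}
By \eqref{abel-inv} the functional equals $-\pi^{-1}\int Q_v'\,d\omega'$, where
$\omega'=\omega*y_+^{-1/2}$ if $v$ is real and $\omega'=\omega$ if $v$ is
complex. In both cases $\omega'$ is supported in $[y_0,\infty)$ and smooth on
$(y_0,\infty)$. Now use that $u\mapsto2\cosh u-2$ is a local diffeomorphism for
$u\neq0$.
\end{proof}

Next we consider the Klein--Gordon equation on $\R^r$. Put
\[
\|u\|^2=\sum_vb_vu_v^2,\qquad
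\lambda(\nu)=\sum_vb_v^{-1}(\rho_v^2+\nu_v^2).
\]
Let $\mathcal E(t,\cdot)$ be the distribution on $\R^r$ with Fourier transform
$\cos(t\sqrt{\lambda(\nu)})$. It is supported in $\|u\|\le|t|$. For $t>0$ it is
given by the classical formula
\begin{equation}\label{kg}
\mathcal E(t,u)=\partial_t\sum_{k\ge0}a_k\,e_{k+(1-r)/2}(t^2-\|u\|^2),
\qquad a_0\ne0,
\end{equation}
where $e_s(x)=x_+^s/s!$, continued analytically in $s$, and $a_k=O(C^k/k!)$.
For $\phi\in C_c^\infty(\R)$ put $g_\phi=\int\phi(t)\mathcal E(t,\cdot)\,dt$.
This function is smooth, compactly supported and even in each variable. For a
distribution $\mu$ on $\R^r$ we define a distribution $W_\mu$ on $\R$ by
$W_\mu(\phi)=\mu(g_\phi)$.

\begin{lem}\label{lem-wave}
\begin{enumerate}
\item If $\mu$ vanishes for $\|u\|<R$, then $W_\mu$ vanishes for $|t|<R$.
\item Let $\mu=\otimes_v\mu_v$ and suppose that $W_\mu$ is singular at $t>0$.
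Then $t=\|u\|$ for some $u$ in the support of $\mu$ such that, for each $v$,
either $u_v=0$ or $\mu_v$ is singular at $u_v$.
\item If $\mu=\delta_u$ with $u\ne0$, then $W_\mu$ depends only on $\|u\|$ and
is singular at $\|u\|$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the support of $\mathcal E$, and (3) from \eqref{kg}. By
\eqref{kg} the wave front set of $\mathcal E$ over $t>0$ lies in the conormal
bundle of the cone $t=\|u\|$. By \cite[Theorem 8.2.13]{Ho}, a singularity of
$W_\mu$ at $t$ therefore requires a point $(u,\xi)$ in the wave front set of
$\mu$ such that $\|u\|=t$ and $\xi$ is a non-zero multiple of $(b_vu_v)_v$. If
$u_v\ne0$, then $\xi_v\ne0$, and $\mu_v$ is singular at $u_v$ by
\cite[Theorem 8.2.9]{Ho}.
\end{proof}

\section{Arithmetic quotients and lengths}

Let $\Gamma$ and $K_f$ be as in the introduction. By strong approximation $K_f$
is open and compact, $\Gamma=G(F)\cap K_f$, and
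\[
X=G(F)\bs G(\A)/\K_\infty K_f.
\]
From now on our test functions are
\begin{equation}\label{test}
f=f_\infty\otimes f_{\fin},\qquad f_{\fin}=\vol(K_f)^{-1}{\bf 1}_{K_f},
\end{equation}
where $f_\infty$ has Abel transform $g$. Choose an orthonormal basis of cusp
forms on $X$ which are eigenfunctions of the Laplacians of all factors. Let
$\nu^{(j)}\in\C^r$ be their spectral parameters, so that
$\lambda_j=\lambda(\nu^{(j)})$. The number of $\lambda_j\le\lambda$ grows at
most polynomially \cite{Do}. The trace of $f$ on the cuspidal subspace is
\[
D(g):=\sum_jh(\nu^{(j)}).
\]
We regard $D$ as an even distribution on $\R^r$. Then $W=W_D$ by
\eqref{wave-trace}.

We now introduce the numbers that index the terms of the trace formula. A number
\emph{of the first kind} for $F$ is a non-zero $\beta\in\cO_F$. For an embedding
$\sigma\colon F\to\C$ we then put $\beta_\sigma=\sigma(\beta)$. A number
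\emph{of the second kind} is a root $\beta$ of a polynomial $z^2-\tau z+1$,
$\tau\in\cO_F$, which is irreducible over $F$. In this case $\beta_\sigma$
denotes a root of $z^2-\sigma(\tau)z+1$; it is determined up to inversion. For
both kinds we put
\[
u_v(\beta)=2\log|\beta_\sigma|,\qquad
\ell_I(\beta)=\Bigl(\sum_{v\in I}b_vu_v(\beta)^2\Bigr)^{1/2},\qquad
\ell(\beta)=\ell_{S_\infty}(\beta),
\]
where $\sigma$ induces $v$ and $I\subset S_\infty$. If $\beta$ is an eigenvalue
of a semisimple element of $\Gamma$, then $\ell(\beta)$ is its translation
length. A pair $(\beta,I)$ is called \emph{admissible} if $I=S_\infty$, or if
$\beta\in\cO_F^\times$ and $I$ omits exactly one place.

\begin{lem}\label{lem-height}
There is $C>0$ such that $\hgt(\beta)\le C\ell_I(\beta)$ for all admissible
pairs. In particular, only finitely many admissible pairs satisfy
$\ell_I(\beta)\le L$.
\end{lem}
\begin{proof}
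We have $|u_v(\beta)|\ll\ell_I(\beta)$ for $v\in I$. If a place is omitted, then
$\beta$ is a unit, and the product formula gives the same bound at that place.
Since $\beta$ is an algebraic integer, its height is at most the largest value
of $\log^+|\cdot|$ on its conjugates. The last assertion is Northcott's theorem.
\end{proof}

Let $\mu=\otimes_v\mu_v$ be a distribution on $\R^r$. We say that $\mu$ is a
\emph{term attached to $\beta$} in each of the following two cases.
\begin{enumerate}
\item[(A)] For every $v$, the factor $\mu_v$ vanishes for $|u|<|u_v(\beta)|$ and
is smooth for $|u|>|u_v(\beta)|$.
\item[(B)] $\beta\in\cO_F^\times$, and there is $w\in S_\infty$ such that $\mu_w$
is smooth outside $u_w(\beta)$ and $\mu_v=\delta_{u_v(\beta)}$ for $v\ne w$.
\end{enumerate}
We apply Lemma \ref{lem-wave}. In case (A), $W_\mu$ vanishes for
$|t|<\ell(\beta)$, and its only possible positive singularity is $\ell(\beta)$.
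In case (B) put $I=S_\infty\setminus\{w\}$. Then $W_\mu$ vanishes for
$|t|<\ell_I(\beta)$, and its only possible positive singularities are
$\ell_I(\beta)$ and $\ell(\beta)$. If $\mu$ is smooth, then $W_\mu$ is smooth for
$t>0$. By Lemma \ref{lem-height}, a sum which contains finitely many terms
attached to each $\beta$ is locally finite.

\section{Eisenstein series and intertwining operators}

Let $\cX$ be the group of unitary characters of $F^\times\bs\A^\times$. It is a
countable union of lines $\{\chi|\cdot|_\A^{it}\}$. Let $I(\chi)$ be the
representation of $G(\A)$ obtained by normalized induction from
$m(x)n(z)\mapsto\chi(x)$, realized on functions on $\K$. Let
$M(\chi)\colon I(\chi)\to I(\chi^{-1})$ be the standard intertwining operator.
A prime on an operator denotes the derivative at $s=0$ along
$\chi|\cdot|_\A^s$.

Let $\Lambda(s,\chi)=\prod_vL(s,\chi_v)$ be the completed Hecke $L$-function. By
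its functional equation we may write
\[
M(\chi)=\frac{\Lambda(1,\chi^{-1})}{\Lambda(1,\chi)}\bigotimes_vR_v(\chi_v),
\]
where the $R_v$ are the normalized local intertwining operators
\cite[\S4]{GJ}, \cite[\S5]{LL}. They are analytic and invertible for unitary
$\chi_v$. At the archimedean places, and at almost all finite places, $R_v$ acts
on the spherical vector by a constant. Hence there is a finite set $S$ of finite
places, depending only on $K_f$, such that on the range of $I(\chi,f)$ we have
\begin{equation}\label{log-der}
M(\chi)^{-1}M'(\chi)=-\frac{\Lambda'}{\Lambda}(1,\chi)
-\frac{\Lambda'}{\Lambda}(1,\chi^{-1})
+\sum_{v\in S}R_v(\chi_v)^{-1}R_v'(\chi_v).
\end{equation}

For a function $B$ on $\A^\times$ put
$\widehat B(\chi)=\int B(x)\chi(x)\,d^\times x$. Then
$\tr I(\chi,f)=\widehat A(\chi)$, where
\[
A(x)=|x|_\A\int_{\K}\int_\A f(k^{-1}m(x)n(z)k)\,dz\,dk.
\]
By \eqref{abel}, and up to the normalization of measures,
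\begin{equation}\label{A-factor}
A(x)=g(u(x))A_{\fin}(x_{\fin}),\qquad u(x)=(2\log|x_v|)_{v\in S_\infty}.
\end{equation}
The function $A_{\fin}$ is locally constant. It is supported in $\hO^\times$,
because the elements of $K_f$ have integral eigenvalues. Moreover
$\widehat A(\chi^{-1})=\widehat A(\chi)$.

Thus $\widehat A(\chi)=0$ unless $\chi$ has bounded conductor and
$\chi_\infty(x)=e^{i\langle\nu,u(x)\rangle}$ for some $\nu=\nu(\chi)\in\R^r$.
By Dirichlet's unit theorem the corresponding $\nu(\chi)$ lie, with bounded
multiplicity, on a lattice of parallel lines. So a function on $\cX$ which is
supported on these characters and decreases rapidly in $\nu(\chi)$ is
integrable. We shall use the Poisson summation formula
\begin{equation}\label{poisson}
\int_\cX\widehat B(\chi)\,d\chi=c\sum_{\alpha\in F^\times}B(\alpha),
\end{equation}
where $c>0$ depends only on the measures. It holds if $B$ and $\widehat B|_\cX$
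are integrable and the periodization of $B$ is continuous.

\section{The spectral side of the trace formula}

For $\SL(2)$ the trace formula $J_{\spec}(f)=J_{\geo}(f)$ is written out in
\cite[\S5]{LL}; see also \cite{Ar} and, for $\GL(2)$, \cite[\S6]{GJ}. The
residual spectrum consists of the constant functions, and
\begin{equation}\label{spec-side}
\begin{split}
J_{\spec}(f)=D(g)+\int_{G(\A)}f
&+c_1\sum_{\chi^2=1}\tr\bigl(M(\chi)I(\chi,f)\bigr)\\
&+c_2\int_\cX\tr\bigl(M(\chi)^{-1}M'(\chi)I(\chi,f)\bigr)\,d\chi.
\end{split}
\end{equation}
The values of the constants $c_1$ and $c_2$ play no role.

\begin{prop}\label{prop-spec}
As a distribution in $g$, the difference $J_{\spec}(f)-D(g)$ is the sum of a
smooth function and of terms attached to numbers of the first kind, with
finitely many terms for each number.
\end{prop}
\begin{proof}
The second summand in \eqref{spec-side} is $h(i\rho)$, where $\rho=(\rho_v)_v$.
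Only finitely many quadratic characters contribute to the third summand, and
each gives a multiple of $h(0)$. These distributions are smooth.

We insert \eqref{log-der} in the integral. Since $\widehat A$ is invariant under
$\chi\mapsto\chi^{-1}$, the first two summands in \eqref{log-der} give the same
contribution. On the line through the trivial character each of them is taken as
a principal value. Write $\Lambda$ as the product of its archimedean factors and
its finite part $L_{\fin}$. There are three kinds of integrals.

{\bf Case 1: the operators $R_v$, $v\in S$.}
The function $f_{\fin}$ is a finite sum of factorizable functions supported in
$K_f$, and we treat each of these separately. The function
\[
\chi_v\mapsto\tr\bigl(R_v(\chi_v)^{-1}R_v'(\chi_v)I(\chi_v,f_v)\bigr)
\]
is smooth and supported on finitely many circles in the dual group of
$F_v^\times$. Hence it is the transform of a locally constant integrable
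function $B_v$ on $F_v^\times$. So the integrand is $\widehat B(\chi)$, where $B$
is obtained from $A$ by replacing the factor at $v$ by $B_v$. If
$B(\alpha x)\ne0$ with $\alpha\in F^\times$ and $x$ in a compact set, then
$\alpha$ and $\alpha^{-1}$ are bounded at all places other than $v$, and by the
product formula also at $v$. So the periodization of $B$ is a locally finite
sum. By \eqref{poisson} the integral is a sum of multiples of $g(u(\alpha))$,
where $\alpha\in F^\times$ is a unit outside $v$. One of $\alpha^{\pm1}$ is
integral. Thus these are terms of type (A).

{\bf Case 2: the factor of $\Lambda$ at $w\in S_\infty$.}
Its logarithmic derivative is a function $\psi_w(\nu_w)$. Up to affine changes
it is the digamma function on the line $\Re s=1/2$ if $w$ is real, and on the
line $\Re s=1$ if $w$ is complex. So $\psi_w$ is smooth, it grows
logarithmically, and its $k$-th derivative is $O((1+|\nu_w|)^{-k})$ for $k\ge1$.
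Its inverse Fourier transform $\kappa_w$ is therefore smooth outside $0$. The
integrand is $\widehat B(\chi)$, where $B$ is obtained from \eqref{A-factor} by
convolving $g$ with $\kappa_w$ in the variable $u_w$. The result is a Schwartz
function, and its support is bounded in the other variables. As in Case 1 the
periodization is locally finite. By \eqref{poisson} the integral is a multiple
of
\[
\sum_{\alpha\in\cO_F^\times}A_{\fin}(\alpha)\,(\kappa_w*g)(u(\alpha)).
\]
These are terms of type (B).

{\bf Case 3: the finite part of $\Lambda$.}
Fix a line in $\cX$ and a character $\chi$ on it, which we take to be trivial if
the line contains the trivial character. We have to integrate
\[
\frac{L_{\fin}'}{L_{\fin}}(1+s,\chi)\,\widehat A(\chi|\cdot|_\A^s)
\]
over $\Re s=0$. The second factor is entire and decreases rapidly in vertical
strips. The first factor is holomorphic for $\Re s\ge0$, apart from a simple
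pole at $s=0$ if $\chi=1$. By the standard zero-free region
\cite[Theorem 5.35]{IK} it grows at most polynomially there. We move the contour
to $\Re s=1$. The pole contributes a multiple of $h(0)$, which is smooth.

On the new contour we expand the logarithmic derivative in its Dirichlet series.
The sum over the prime powers, the integral and the sum over the lines converge
absolutely together. Then we move each integral back. Up to sign we obtain
\[
\sum_{\pf}\sum_{k\ge1}\frac{\log N\pf}{N\pf^k}
\int_\cX\chi(\pf)^k\widehat A(\chi)\,d\chi,
\]
where $\chi(\pf)=0$ if $\chi$ is ramified at $\pf$. The function
$\chi(\pf)^k\widehat A(\chi)$ is the transform of the convolution of $A$ with
the normalized Haar measure on the set of elements of valuation $k$ in
$F_\pf^\times$. By \eqref{poisson} its integral is a sum of multiples of
$g(u(\alpha))$, where $\alpha\cO_F=\pf^k$. These are terms of type (A), and
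$\alpha$ determines the pair $(\pf,k)$.
\end{proof}

\section{The geometric side of the trace formula}

The geometric side is a sum of central, elliptic, hyperbolic and unipotent
contributions. For a compactly supported test function it has finitely many
non-zero summands. We recall their form.

The central contribution is a multiple of $f(1)+f(-1)$. The elliptic
contribution is
\begin{equation}\label{elliptic}
\sum_{\{\gamma\}}\vol(G_\gamma(F)\bs G_\gamma(\A))
\int_{G_\gamma(\A)\bs G(\A)}f(x^{-1}\gamma x)\,dx,
\end{equation}
where $\{\gamma\}$ runs over the conjugacy classes in $G(F)$ with irreducible
characteristic polynomial. The hyperbolic contribution is a multiple of
\begin{equation}\label{hyperbolic}
\sum_{\alpha\in F^\times\setminus\{\pm1\}}\int_\K\int_\A
f\bigl(k^{-1}n(-z)m(\alpha)n(z)k\bigr)\sum_v\log\|(1,z_v)\|_v\,dz\,dk.
\end{equation}
Here $\|(1,z)\|_v=\max(1,|z|_v)$ if $v$ is finite and
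$\|(1,z)\|_v=(1+|z|^2)^{\rho_v}$ if $v\in S_\infty$. The unipotent contribution
is a linear combination of the residues and constant terms at $s=1$ of the Tate
integrals
\begin{equation}\label{unipotent}
\int_{\A^\times}\int_\K f(\pm k^{-1}n(z)k)\,dk\;\chi(z)|z|_\A^s\,d^\times z,
\qquad\chi\in\cX,\ \chi^2=1.
\end{equation}
Only finitely many $\chi$ give a non-zero integral.

\begin{prop}\label{prop-geo}
As a distribution in $g$, $J_{\geo}(f)$ is a sum of terms of type \textup{(A)},
with finitely many terms attached to each number.
\begin{enumerate}
\item The central, hyperbolic and unipotent contributions are attached to
numbers of the first kind.
\item A non-zero summand of \eqref{elliptic} is attached to an eigenvalue $\beta$
of $\gamma$. This is a number of the second kind, and
$\beta+\beta^{-1}\in\tr(K_f)$.
\item If $u_v(\beta)\ne0$ for all $v$, then the summand in \textup{(2)} equals
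$c_\gamma\,g(u(\beta))$ with $c_\gamma\ge0$. If $\gamma\in\Gamma$, then
$c_\gamma>0$.
\end{enumerate}
\end{prop}
\begin{proof}
By continuity we may assume that $f_\infty=\otimes_{v\in S_\infty}f_v$. A class
contributes only if it is conjugate into $K_f$ under $G(\A_f)$. So
$\alpha\in\cO_F^\times$ in \eqref{hyperbolic}, and
$\tr\gamma\in F\cap\tr(K_f)\subset\cO_F$ in \eqref{elliptic}. Each summand is a
finite linear combination of products of local integrals over $v\in S_\infty$,
with coefficients that depend only on $f_{\fin}$. We list the local integrals.

For the central elements we get $k_v(0)$. From \eqref{unipotent} we get
\[
\int_{F_v}k_v(|z|^2)\,dz\qquad\text{and}\qquad
\int_{F_v}k_v(|z|^2)\log|z|\,dz,
\]
or zero if $\chi_v$ is the sign character. We attach these contributions to
$\beta=1$.

Suppose that the class is regular and splits over $F_v$. Let $a\in F_v$ be an
eigenvalue and $y_0=|a|^2+|a|^{-2}-2$. The ordinary and the weighted orbital
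integral are multiples of
\begin{equation}\label{split}
\int_{F_v}k_v\bigl(y_0+|a-a^{-1}|^2|z|^2\bigr)p(z)\,dz,
\end{equation}
with $p(z)=1$ and $p(z)=\log(1+|z|^2)$, respectively.

Finally, suppose that $v$ is real and the eigenvalues are $e^{\pm i\theta}$ with
$\sin\theta\ne0$. Then $u_v(\beta)=0$, and in polar coordinates the orbital
integral is a multiple of
\[
\int_0^\infty k_v(4\sin^2\theta\,\sinh^2s)\sinh s\,ds.
\]

Lemma \ref{lem-abel} applies to each of these integrals, with
$u_0=|u_v(\beta)|$. This proves (1) and (2). Under the assumption of (3) the
class splits at all archimedean places. By \eqref{abel}, the integral
\eqref{split} with $p=1$ is a positive multiple of $g_v(u_v(\beta))$. The orbital
integral of $f_{\fin}$ is non-negative, and it is positive if $\gamma\in K_f$.
\end{proof}

We can now prove a Poisson relation for the cuspidal spectrum.

\begin{theo}\label{thm-poisson}
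\begin{enumerate}
\item Every $t\in\Sigma(X)$ equals $\ell_I(\beta)$ for an admissible pair
$(\beta,I)$ such that either $\beta$ is of the first kind, or $\beta$ is of the
second kind and $\beta+\beta^{-1}\in\tr(K_f)$.
\item Let $\eps$ be a number of the second kind which is an eigenvalue of an
element of $\Gamma$. Suppose that for every admissible pair with
$\ell_I(\beta)=\ell(\eps)$ the number $\beta$ is of the second kind and
satisfies $u_v(\beta)\ne0$ for all $v$. Then $\ell(\eps)\in\Sigma(X)$.
\end{enumerate}
\end{theo}
\begin{proof}
By the trace formula and Propositions \ref{prop-spec} and \ref{prop-geo}, $D$ is
the sum of a smooth function and a locally finite sum of terms. Since $W=W_D$,
part (1) follows from the description of the singularities of $W_\mu$ in
Section 3.

In (2) the hypothesis applies to $(\eps,S_\infty)$ itself, so $\ell(\eps)>0$. It
also shows that the only terms which can be singular at $\ell(\eps)$ are
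elliptic terms as in Proposition \ref{prop-geo}(3) with
$\|u(\beta)\|=\ell(\eps)$. Their coefficients are non-negative, and at least one
is positive. By Lemma \ref{lem-wave}(3) they are multiples of one and the same
distribution in $t$, which is singular at $\ell(\eps)$.
\end{proof}

\section{Algebraic points on a logarithmic quadric}

In this section ``definable'' refers to the o-minimal structure
$\R_{\mathrm{an},\exp}$. For $Y\subset\R^N$ let $Y(k,H)$ be the set of points of
$Y$ whose coordinates are algebraic of degree at most $k$ and satisfy
$\hgt\le\log H$. We need three results.

The first is Pila's counting theorem \cite[Theorem 3.6]{Pi}, which is also
stated in \cite[Theorem 7.3]{HP}. Let $Y$ be definable, $k\ge1$ and $\eta>0$.
Then there are finitely many definable families of blocks contained in $Y$ such
that, for every $H\ge1$, the set $Y(k,H)$ is covered by $O(H^\eta)$ members of
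these families. We use only two properties of a block of dimension $e$. It has
dimension $e$ at each of its points, and it lies in a semialgebraic set of
dimension $e$.

The second is that every definable set has a decomposition into finitely many
analytic cells \cite[\S8]{DM}.

The third is Ax's theorem \cite[Theorem 3]{Ax}. Let $z_1,\dots,z_l$ be real
analytic functions on a connected real analytic manifold which are linearly
independent over $\Q$ modulo constants. Let $e$ be the generic rank of their
Jacobian matrix. Then the field generated by the $z_i$ and the $e^{z_i}$ has
transcendence degree at least $l+e$ over $\R$.

\begin{prop}\label{prop-cover}
Let $q$ and $q'$ be positive definite real quadratic forms on $\R^r$ and
$\R^{r'}$, and put
\[
Y=\{(x,y)\in\R_{>0}^r\times\R_{>0}^{r'}\colon q(\log x)=q'(\log y)\}.
\]
Let $k\ge1$ and $\eta>0$. For $H\ge1$ the set $Y(k,H)$ is covered by $O(H^\eta)$
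subsets of $Y$ with the following property. For each subset there are
$c_1,\dots,c_{r'}\in\Q$ such that $\log x_1-\sum_jc_j\log y_j$ is constant on
it.
\end{prop}
\begin{proof}
The set $Y$ is definable. We apply Pila's theorem and decompose the total spaces
of the finitely many families into analytic cells. Then every block is a union
of a bounded number of analytic cells. A block of dimension $e$ has dimension
$e$ at each point, so it is covered by the closures of its $e$-dimensional
cells. It is therefore enough to find the $c_j$ for such a cell $Z$. If $e=0$,
we take $c_j=0$.

Let $e>0$. Among the functions $\log x_i$, $\log y_j$ on $Z$ choose a maximal
set $z_1,\dots,z_l$ which is linearly independent over $\Q$ modulo constants.
Then on $Z$ we have
\[
\log x=a+Pz,\qquad\log y=a'+P'z
\]
with constant vectors $a$, $a'$ and rational matrices $P$, $P'$. In particular,
the Jacobian matrix of $z$ has rank $e$. Since $Z$ lies in a semialgebraic set
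of dimension $e$, the functions $e^{z_i}$ generate a field of transcendence
degree at most $e$. By Ax's theorem $z_1,\dots,z_l$ are algebraically
independent over $\R$.

So $q(a+Pz)=q'(a'+P'z)$ is an identity of polynomials in $z$. Its quadratic part
is $q(Pz)=q'(P'z)$. As $q$ is positive definite, we get $\ker P'\subset\ker P$.
Hence the first row of $P$ is a rational linear combination of the rows of $P'$.
The coefficients of this combination are the required $c_j$.
\end{proof}

\section{Coincidences of lengths}

Let $F'$ be a second number field, of degree $d'$, with its own constants $b'_v$
and lengths $\ell'_I$. The case $F'=F$ is allowed. Fix a finite Galois extension
$E$ of $\Q$ which contains $F$, $F'$ and all roots of unity of degree at most
$2d$.

Consider the $\Q$-vector space $\Qb^\times\otimes_\Z\Q$, written additively, and
let $[x]$ be the class of $x\in\Qb^\times$. The group $\Gal(\Qb/\Q)$ acts on it,
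and $\log|\cdot|$ is a linear form on it. For a number $\beta$ of either kind
let $V_\beta$ be the span of the $[\beta_\sigma]$. This is the Galois submodule
generated by $[\beta]$. If $\beta$ belongs to $F'$ in the sense of Section 3,
that is, if it is of the first or second kind for $F'$, then
$\dim V_\beta\le d'$.

A number $\eps$ of the second kind for $F$ is called \emph{generic} if it has
the following two properties for every embedding $\sigma\colon F\to\C$.
\begin{enumerate}
\item[(G1)] $|\eps_\sigma|\ne1$.
\item[(G2)] Some element of $\Gal(\Qb/E)$ inverts $\eps_\sigma$ and fixes
$\eps_{\sigma'}$ for all $\sigma'\ne\sigma$.
\end{enumerate}
In this case the $[\eps_\sigma]$ are non-zero, and $\Gal(\Qb/E)$ acts on them by
$d$ distinct non-trivial characters. So they form a basis of $V_\eps$, and the
lines $\Q[\eps_\sigma]$ are the only lines in $V_\eps$ which are stable under
$\Gal(\Qb/E)$. The group $\Gal(\Qb/\Q)$ permutes these lines transitively.
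Hence $V_\eps$ is an irreducible $\Gal(\Qb/\Q)$-module.

\begin{lem}\label{lem-galois}
Let $\eps$ be generic, and let $\beta$ be a number of either kind for $F'$ such
that $V_\eps\subset V_\beta$. Then $\beta$ is of the second kind and $d\le d'$.
If $d=d'$, then $|\beta_{\sigma'}|\ne1$ for all $\sigma'\colon F'\to\C$, and
there are an embedding $\sigma\colon F\to\C$ and $c\in\Q^\times$ such that
\[
\sigma(F)=F',\qquad[\beta]=c\,[\eps_\sigma].
\]
\end{lem}
\begin{proof}
If $\beta$ were of the first kind, then $\Gal(\Qb/E)$ would act trivially on
$V_\beta$, contrary to (G2). Comparing dimensions gives $d\le d'$.

Let $d=d'$. Then $V_\beta=V_\eps$, and the $[\beta_{\sigma'}]$ form a basis. Each
of them spans a line which is stable under $\Gal(\Qb/E)$. So each is a non-zero
multiple of some $[\eps_\sigma]$, and (G1) gives $|\beta_{\sigma'}|\ne1$. In
particular $[\beta]=c[\eps_\sigma]$ for some $\sigma$ and $c$. Distinct
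embeddings give distinct lines in both bases. Hence the stabilizer of
$\Q[\beta]$ in $\Gal(\Qb/\Q)$ is $\Gal(\Qb/F')$, and that of $\Q[\eps_\sigma]$
is $\Gal(\Qb/\sigma(F))$. Thus $F'=\sigma(F)$.
\end{proof}

We call a generic $\eps$ \emph{exceptional for $F'$} if there is an admissible
pair $(\beta,I)$ for $F'$ such that
\begin{equation}\label{exceptional}
\ell'_I(\beta)=\ell(\eps)\qquad\text{and}\qquad V_\eps\not\subset V_\beta.
\end{equation}

\begin{prop}\label{prop-coinc}
For every $\eta>0$ and $L\ge1$, the number of $\eps$ which are exceptional for
$F'$ and satisfy $\ell(\eps)\le L$ is $O(e^{\eta L})$.
\end{prop}
\begin{proof}
We may fix $I$. It is not empty, because $\ell(\eps)>0$. For each exceptional
$\eps$ choose $\beta$ as in \eqref{exceptional}, and put
\[
x_v=e^{u_v(\eps)}\quad(v\in S_\infty),\qquad y_w=e^{u_w(\beta)}\quad(w\in I).
\]
Each $x_v$ is the product of a conjugate of $\eps$ and its complex conjugate,
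and similarly for $y_w$. So these numbers are algebraic of degree at most some
$k=k(d,d')$. Moreover $[x_v]\in V_\eps$ and $[y_w]\in V_\beta$, and $[x_v]\ne0$
by (G1). Let $Y$ be the set of Proposition \ref{prop-cover} for the two diagonal
forms that define $\ell^2$ and $(\ell'_I)^2$. By Lemma \ref{lem-height} we have
$(x,y)\in Y(k,e^{CL})$ for a constant $C$. So the points $(x,y)$ lie in
$O(e^{\eta L/2})$ of the subsets given by that proposition. It suffices to show
that each subset accounts for $O(L^{C'})$ numbers $\eps$, with constants that do
not depend on the subset.

Fix a subset and a pair $(\eps^0,\beta^0)$ whose point $(x^0,y^0)$ lies in it.
Let $E_0$ be the Galois closure of $E(\eps^0,\beta^0)$ over $\Q$. Its degree is
bounded in terms of $E$, $d$ and $d'$. For any other pair $(\eps,\beta)$ which
belongs to the same subset we have
\[
[x_1]-\sum_wc_w[y_w]=[x_1^0]-\sum_wc_w[y_w^0].
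\]
The right hand side is fixed by $\Gal(\Qb/E_0)$. So for $s$ in this group,
\[
s[x_1]-[x_1]=\sum_wc_w\bigl(s[y_w]-[y_w]\bigr)\in V_\eps\cap V_\beta.
\]
This intersection is zero, since $V_\eps$ is irreducible and is not contained in
$V_\beta$. Thus $\Gal(\Qb/E_0)$ fixes $[x_1]$. It is a normal subgroup and
$[x_1]$ generates $V_\eps$, so it fixes $[\eps]$. Its elements map $\eps$ to
$\eps^{\pm1}$, and $[\eps]\ne0$. Therefore $\eps\in E_0$.

It remains to count the units of $E_0$ of height at most $CL$. The logarithmic
embedding maps the units to a real vector space of dimension at most
$[E_0:\Q]$, on which the height extends to a norm. By the theorems of Northcott
and Kronecker, the distance between distinct image points is bounded below in
terms of $[E_0:\Q]$. The size of the fibres, which is the number of roots of
unity in $E_0$, is bounded above in terms of $[E_0:\Q]$. Comparing volumes, we
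find $O(L^{[E_0:\Q]})$ units.
\end{proof}

\section{Proof of the main theorem}

We keep the notation of the previous section. First we produce singularities of
the wave trace which are not exceptional.

\begin{prop}\label{prop-key}
Let $\cU\subset K_f$ be a non-empty open set. Then there is
$\gamma\in\Gamma\cap\cU$ with a generic eigenvalue $\eps$ such that
$\ell(\eps)\in\Sigma(X)$ and $\eps$ is not exceptional for $F'$.
\end{prop}
\begin{proof}
After shrinking $\cU$ we may assume that it is a product of local open sets,
almost all equal to $G(\cO_v)$. For each embedding $\sigma\colon F\to\C$ choose
a rational prime $p_\sigma\ge5$ which splits completely in $E$ and above which
all factors of $\cU$ are equal to $G(\cO_v)$. We take these primes distinct.
Let $\Pf_\sigma$ be a prime of $E$ above $p_\sigma$. As $\sigma'$ runs over the
embeddings of $F$, the primes $\sigma'^{-1}(\Pf_\sigma)$ of $F$ are distinct and
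have residue field $\mathbb F_{p_\sigma}$.

For $p\ge5$ the polynomial $z^2-\tau z+1$ over $\mathbb F_p$ is irreducible for
some $\tau$ and has two distinct roots in $\mathbb F_p$ for some other $\tau$.
Every $\tau$ is a trace in $\SL(2,\mathbb F_p)$. So we can shrink $\cU$ in such a
way that, for every $\sigma$, the characteristic polynomial of each of its
elements is irreducible modulo $\sigma^{-1}(\Pf_\sigma)$ and splits with distinct
roots modulo $\sigma'^{-1}(\Pf_\sigma)$ for $\sigma'\ne\sigma$. Then an
eigenvalue of any $\gamma\in G(F)\cap\cU$ is of the second kind. It satisfies
(G2), as one sees by taking a Frobenius element at $\Pf_\sigma$.

By strong approximation there is $\gamma_0\in G(F)\cap\cU$ whose lower left
entry $c_0$ is non-zero. Choose an integer $N\ge1$ such that
$\gamma_0\,n(N\hO)\subset\cU$. For $j\in\Z$ put $\gamma_j=\gamma_0\,n(Nj)$. Then
\[
\gamma_j\in\Gamma\cap\cU,\qquad\tr\gamma_j=\tr\gamma_0+c_0Nj.
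\]
Let $\eps^{(j)}$ be an eigenvalue of $\gamma_j$. These numbers are distinct. For
large $j$ all conjugates of $\tr\gamma_j$ have absolute value greater than $2$,
so that $\eps^{(j)}$ satisfies (G1). Moreover $\ell(\eps^{(j)})\ll\log j$.

We apply Proposition \ref{prop-coinc} twice, once to $F'$ and once to $F$ with
its own metric. It shows that among the $\eps^{(j)}$ with $J\le j\le2J$ only
$O(J^{1/2})$ are exceptional for $F$ or for $F'$. So for large $J$ we can choose
$\eps=\eps^{(j)}$ which is exceptional for neither.

Let $(\beta,I)$ be an admissible pair for $F$ with $\ell_I(\beta)=\ell(\eps)$.
Then $V_\eps\subset V_\beta$. By Lemma \ref{lem-galois}, applied with $F$ in
place of $F'$, the number $\beta$ is of the second kind and $u_v(\beta)\ne0$ for
all $v$. Now Theorem \ref{thm-poisson}(2) gives $\ell(\eps)\in\Sigma(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
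The two wave traces agree, so $\Sigma(X)=\Sigma(X')$. By symmetry we may assume
that $d\ge d'$. Let $\eps$ be given by Proposition \ref{prop-key} with
$\cU=K_f$. Then $\ell(\eps)\in\Sigma(X')$. By Theorem \ref{thm-poisson}(1) for
$X'$, there is an admissible pair $(\beta,I)$ for $F'$ with
$\ell'_I(\beta)=\ell(\eps)$. Since $\eps$ is not exceptional, we have
$V_\eps\subset V_\beta$. Lemma \ref{lem-galois} shows first that $d=d'$ and then
that $F\cong F'$.

An isomorphism $F\to F'$ induces an isometry $\widetilde X\to\widetilde X'$ for
the standard metrics. It carries $\Gamma$ to a congruence subgroup of
$\SL(2,F')$, and any two congruence subgroups are commensurable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm-adelic}]
Now $F'=F$ and $\ell'=\ell$. Let $K_f'$ be the closure of $\Gamma'$. Fix
$k_0\in K_f$ and an integer $N\ge1$. We apply Proposition \ref{prop-key} to
\[
\cU=\{k\in K_f\colon\tr k\in\tr k_0+N\hO\}
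\]
and obtain $\gamma$ and $\eps$. As in the previous proof, Theorem
\ref{thm-poisson}(1) and Lemma \ref{lem-galois} give a number $\beta$ of the
second kind, $\sigma\in\Aut(F)$ and $c\in\Q^\times$ such that
\[
\beta+\beta^{-1}\in\tr(K_f'),\qquad\ell(\beta)=\ell(\eps),\qquad
[\beta]=c\,[\eps_\sigma].
\]
The automorphism $\sigma$ permutes the archimedean places and the metric is
standard, so $\ell(\beta)=|c|\,\ell(\eps)$. Hence $c=\pm1$. After inverting
$\beta$ if necessary, we have $\beta=\zeta\eps_\sigma$ with a root of unity
$\zeta$.

Each element of $\Gal(\Qb/F)$ acts on the line $\Q[\beta]$ by a sign. It raises
$\beta$ and $\eps_\sigma$, and hence also $\zeta$, to the power given by this
sign. So $\zeta$ has degree at most $2d$, and therefore $\zeta\in E$. By (G2)
some element of $\Gal(\Qb/E)$ has sign $-1$. Thus $\zeta=\zeta^{-1}$, and
\[
\beta+\beta^{-1}=\pm\sigma(\tr\gamma).
\]
It follows that $\tr\gamma\in\cT(\Gamma')$, and so
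$\tr k_0\in\cT(\Gamma')+N\hO$. Since $N$ is arbitrary and $\cT(\Gamma')$ is
compact, we get $\tr k_0\in\cT(\Gamma')$. This proves
$\cT(\Gamma)\subset\cT(\Gamma')$, and the other inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-principal}]
By Theorem \ref{main-thm} we may assume that $F'=F$. For $\Gamma=\Gamma(\nf)$ we
have
\[
\tr(K_f)=2+\nf^2\hO.
\]
Indeed, $\det(1+B)=1$ implies $\tr B=-\det B$, which gives one inclusion. For
the other use the matrices
$\left(\begin{smallmatrix}1+ab&a\\b&1\end{smallmatrix}\right)$ with
$a,b\in\nf\hO$, and the fact that $\nf\hO$ is a principal ideal of $\hO$.

For a prime $\pf$ put $e=\ord_\pf\nf$. The group $\pf^{2e}/\pf^{2e+2}$ has at
least four elements. Hence there is $\tau\in2+\nf^2\hO$ such that, for every
$\pf$,
\[
\ord_\pf(\tau-2)\le2\ord_\pf\nf+1\qquad\text{and}\qquad
\ord_\pf(\tau+2)\le2\ord_\pf\nf+1.
\]
By Theorem \ref{main-thm-adelic} there is $\sigma\in\Aut(F)$ such that one of
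$\pm\sigma(\tau)$ lies in $2+\nf'^2\hO$. So $\sigma^{-1}(\nf')^2$ divides
$\tau-2$ or $\tau+2$. By the choice of $\tau$, the ideal $\sigma^{-1}(\nf')$
divides $\nf$. In particular the norm of $\nf'$ is at most that of $\nf$. By
symmetry the two norms are equal, and therefore $\nf'=\sigma(\nf)$. The isometry
of $\widetilde X$ induced by $\sigma$ carries $\Gamma(\nf)$ to $\Gamma(\nf')$.
\end{proof}

\end{document}
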